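# The homotopy type of an affine Springer fiber depends only on its root valuation datum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goresky, Kottwitz and MacPherson conjectured that the cohomology of affine Springer fibers is locally constant along root valuation strata. We prove this for every connected reductive group over $\mathbb C((\varepsilon))$ and every parahoric subgroup, with integral coefficients. We also show that the connected components of affine Springer fibers are simply connected, and deduce that the homotopy type is constant on each stratum.

## 1. Introduction

Let $F=\mathbb C((\varepsilon))$, with $\operatorname{val}\varepsilon=1$, and let $\tau$ be the standard topological generator of $\operatorname{Gal}(\bar F/F)$. For a split reductive group, a regular semisimple element $\gamma$ of the Lie algebra is conjugate over $\bar F$ to an element $\tilde\gamma$ of a fixed split Cartan subalgebra. Its *root valuation datum* is the Weyl group orbit of the pair $(w,\rho)$ defined by $w\tau(\tilde\gamma)=\tilde\gamma$ and $\rho(\alpha)=\operatorname{val}\alpha(\tilde\gamma)$. Goresky, Kottwitz and MacPherson [GKM2, §1] conjectured that the cohomology of the affine Springer fiber of $\gamma$ is locally constant when this datum is fixed.

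### Previous results

- For constant $\rho$, the conjecture follows from the Hessenberg pavings of [GKM1].
- For $\mathrm{GL}_n$, Chen [Ch] showed that the $\mathbb Q_\ell$-cohomology of the fiber in the affine Grassmannian depends only on the datum. He obtained the same statement for the associated compactified Jacobian. Kivinen and Tsai [KT] had computed the point counts for $\mathrm{GL}_n$.
- For general groups, Boixeda Alvarez and Hoang [BH, §5.2] showed that the fibers have isomorphic fundamental domains along the strata of "very minimal" elements.

To our knowledge the general conjecture was open outside type A, and its integral and homotopical forms were open even for $\mathrm{GL}_n$.

### New results

Let $G$ be any connected reductive group over $F$, not necessarily split. Let $\mathfrak g$ be its Lie algebra over $F$ and $\mathcal B(G)$ its extended building. We write $gX$ for $\operatorname{Ad}(g)X$. A point $x\in\mathcal B(G)$ determines a parahoric subgroup $P_x$ and Moy–Prasad lattices $\mathfrak g_{x,r}\supset\mathfrak g_{x,r+}$ for $r\in\mathbb R$. Put
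$$X_{x,r}(\gamma)=\{gP_x\in G(F)/P_x : g^{-1}\gamma\in\mathfrak g_{x,r}\},$$
with the classical topology. The usual affine Springer fibers are the spaces $X_{x,0}(\gamma)$.

Let $T\subset G$ be a maximal $F$-torus, with Lie algebra $\mathfrak t$ and absolute root system $\Phi$. Let $\mathfrak t_r$ (resp. $\mathfrak t_{r+}$) consist of the $\gamma\in\mathfrak t$ with $\operatorname{val}d\chi(\gamma)\ge r$ (resp. $>r$) for all absolute characters $\chi$ of $T$. For $\rho:\Phi\to\mathbb Q\cup\{\infty\}$ put
$$S_{\rho,r}=\{\gamma\in\mathfrak t_r:\operatorname{val}\alpha(\gamma)=\rho(\alpha)\text{ for all }\alpha\in\Phi\}.$$
We allow the value $\infty$, so $\gamma$ need not be regular. If $U\subset S_{\rho,r}$ lies in a finite-dimensional $\mathbb C$-subspace of $\mathfrak t$, let $X_{x,r}(U)\subset U\times G(F)/P_x$ be the total space of the fibers over $U$.

**Theorem 1.** *Suppose that $U$ is compact, contractible and semialgebraic. Let $x\in\mathcal B(G)$ and $\gamma\in U$.*

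1. *The inclusion $X_{x,r}(\gamma)\hookrightarrow X_{x,r}(U)$ induces an isomorphism on integral homology.*
2. *If $r=0$, the connected components of both spaces are simply connected, and the inclusion is a homotopy equivalence.*

**Corollary 2.** *The homotopy type of $X_{x,0}(\gamma)$ is constant on $S_{\rho,0}$, and the ring $H^*(X_{x,r}(\gamma),\mathbb Z)$ is constant on $S_{\rho,r}$. Let $S$ be the intersection of $S_{\rho,r}$ with a finite-dimensional subspace of $\mathfrak t$, and let $\pi:X_{x,r}(S)\to S$ be the projection. Then $R^i\pi_*\mathbb Z$ is a local system with stalks $H^i(X_{x,r}(\gamma),\mathbb Z)$.*

**Corollary 3.** *Let $G$ be split, and let $\gamma_0,\gamma_1$ be integral regular semisimple elements with the same root valuation datum. After conjugation by $G(F)$ they have the same centralizer $T$, and the following hold for every $x$.*

1. *There is a homotopy equivalence $X_{x,0}(\gamma_0)\simeq X_{x,0}(\gamma_1)$. On homology it commutes with $T(F)$. If $P_x$ is an Iwahori subgroup, it also commutes with the Springer action of the affine Weyl group on rational homology.*
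2. *If a subgroup $\Lambda\subset T(F)$ meets the maximal bounded subgroup trivially, then $\Lambda\backslash X_{x,0}(\gamma_0)\simeq\Lambda\backslash X_{x,0}(\gamma_1)$.*

**Corollary 4.** *Let $C$ be an integral projective rational curve over $\mathbb C$ with a single singular point, which is planar. The homotopy type of its compactified Jacobian depends only on the embedded topological type of the singularity.*

We do not claim that the fibers are homeomorphic.

### Method

The proof is local and does not use [Ch]. We prove constancy of cohomology with coefficients in sheaves coming from the quotients $\mathfrak g_{x,r}/\mathfrak g_{x,r+}$. Using $\mathfrak{sl}_2$-triples, we raise $r$ until it reaches the depth of $\gamma$. We then pass to the centralizer of the leading term of $\gamma$ and repeat.

These two moves come from the homogeneity method of Waldspurger and DeBacker [De] and from Kim–Murnaghan [KM]. Tsai [Ts, §6] used them to stratify a single affine Springer fiber. To control families we add a singular support estimate, modelled on the one for character sheaves [Mi]. Simple connectivity comes from refining the argument with projective lines that Kazhdan and Lusztig [KL] used for connectedness.

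## 2. Preliminaries

Let $P_x^+$ be the pro-unipotent radical of $P_x$. The quotient $L_x=P_x/P_x^+$ is a connected complex reductive group, and it acts on $V_{x,r}=\mathfrak g_{x,r}/\mathfrak g_{x,r+}$. We use the following standard facts; see [KP], [MP], [Yu, §§1–2], and [PR] with its appendix. Every finite extension $E/F$ is tame, so buildings and Moy–Prasad lattices over $F$ are the Galois fixed points of those over $E$.

**(F1) Nearby points.** Let $x$ lie in the apartment $\mathcal A$ of a maximal split torus $A$. The reduction of $A$ is a maximal torus of $L=L_x$. Write $V=V_{x,r}=\bigoplus_aV^a$ for the weight decomposition. For $v\in X_*(A)\otimes\mathbb R$ and $c\in\mathbb R$ put
$$V_\ge=\bigoplus_{a(v)\ge c}V^a,\qquad V_>=\bigoplus_{a(v)>c}V^a.$$
Let $Q=L_0N\subset L$ be the parabolic subgroup with roots $a(v)\ge0$, where the Levi factor $L_0$ has roots $a(v)=0$.

For all sufficiently small $(v,c)$, the groups $P_{x+v}$ and $P_{x+v}^+$ are the preimages of $Q$ and $N$ in $P_x$. Likewise $\mathfrak g_{x+v,r+c}$ and $\mathfrak g_{x+v,(r+c)+}$ are the preimages of $V_\ge$ and $V_>$ in $\mathfrak g_{x,r}$. Thus $L_{x+v}=L_0$ and $V_{x+v,r+c}=V_\ge/V_>$.

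**(F2) Twisted Levi subgroups.** Let $M\subset G$ be an $F$-subgroup that becomes a Levi subgroup over $\bar F$. There is an $M(F)$-equivariant isometric embedding $\mathcal B(M)\subset\mathcal B(G)$, compatible with field extensions, which takes apartments into apartments. For $x\in\mathcal B(M)$ we have $\mathfrak m_{x,r}=\mathfrak m\cap\mathfrak g_{x,r}$, $P_x^M\subset P_x$ and $P_x^{M,+}\subset P_x^+$. A superscript $M$ denotes an object attached to $M$.

**(F3) Flag varieties.** The space $\mathrm{Fl}_x=G(F)/P_x$ is an increasing union of projective varieties and carries the colimit topology. A subset lies in one of these varieties exactly when its image under $gP_x\mapsto gx$ is bounded. The map $gP_x\mapsto gx$ has finite fibers. The projection $G(F)/P_x^+\to\mathrm{Fl}_x$ is a principal $L_x$-bundle.

Let $G(F)^0$ be the subgroup generated by all parahoric subgroups. The stabilizer of $x$ in $G(F)^0$ is $P_x$, and $G(F)^0/P_x$ is an open and closed component of $\mathrm{Fl}_x$.

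**(F4) The graded Lie algebra.** Identify $V_{x,r}$ with $V_{x,r+1}$ by multiplication by $\varepsilon$, and put
$$\mathfrak h_x=\bigoplus_{r\in\mathbb R/\mathbb Z}V_{x,r}.$$
This is a graded complex reductive Lie algebra with degree zero part $\operatorname{Lie}L_x$ (compare [RY, Theorem 4.1]).

We recall its description. For $E=\mathbb C((\varepsilon^{1/m}))$, decomposing into Galois eigenspaces gives
$$\mathfrak g(E)_{x,r}=\bigoplus_{i=0}^{m-1}\varepsilon^{i/m}\mathfrak g_{x,r-i/m}.$$
So the Lie algebra $\mathfrak h_x$ is unchanged if we pass to $E$ and make the identifications using $\varepsilon^{1/m}$. For suitable $E$ we have $G_E=H\times_{\mathbb C}E$, with $x$ in the apartment of a constant maximal torus. If $X_\alpha\in\operatorname{Lie}H$ has weight $\alpha$ (a root or zero), then $X_\alpha\varepsilon^n$ has degree $\alpha(x)+n$. The map $X_\alpha\varepsilon^n\mapsto X_\alpha$ identifies $\mathfrak h_x$ with $\operatorname{Lie}H$.

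In particular, the trace form of a faithful $F$-representation of $G$ induces a nondegenerate invariant form on $\mathfrak h_x$, under which $V_{x,r}$ is dual to $V_{x,-r}$. An element of a reductive Lie algebra is called *nilpotent* if it is ad-nilpotent and lies in the derived algebra.

Fix $m$ such that $E=\mathbb C((\varepsilon^{1/m}))$ splits $T$. An element of $\mathfrak t$ has an expansion $\sum_{d\in\frac1m\mathbb Z}z_d\varepsilon^d$ with $z_d\in X_*(T)\otimes\mathbb C$. Each term is Galois invariant, so it lies in $\mathfrak t$. We call such a term *homogeneous of degree $d$*. A bar denotes the image in a Moy–Prasad quotient.

**Lemma 2.1.**

(a) *If $X\in\mathfrak g_{x,r}$ is conjugate to an element of $\mathfrak t_{r+}$, then $\bar X\in V_{x,r}$ is nilpotent.*

(b) *Let $\sigma\in\mathfrak t$ be homogeneous of degree $d$, with centralizer $M$, and let $x\in\mathcal B(M)$. Then $\sigma\in\mathfrak m_{x,d}$, and $\bar\sigma$ is semisimple with centralizer $\mathfrak h_x^M$ in $\mathfrak h_x$.*

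*Proof.* Use the description in (F4).

(a) Let $f$ be an invariant polynomial on $\operatorname{Lie}H$, homogeneous of degree $k>0$. Its monomials have total weight zero, so $f(\bar X)$ is the coefficient of $\varepsilon^{kr}$ in $f(X)$. By hypothesis $\operatorname{val}f(X)>kr$. Hence $f(\bar X)=0$ for all such $f$.

(b) Conjugation by $M(E)$ fixes $\sigma$ and lets us assume that $x$ lies in the apartment of $T_E$. Take $T_E$ as the constant torus. Then $\sigma=z\varepsilon^d$ and $\bar\sigma=z$, and the roots vanishing on $z$ are those of $M$. ∎

Throughout, sheaves are sheaves of abelian groups in the classical topology, and equivariant sheaves are meant in the ordinary, non-derived sense. Let $O=Le$ be an orbit with stabilizer $C_L(e)$, and let $L$ act trivially on $U$. Restriction to $U\times\{e\}$ gives an equivalence
$$\{L\text{-equivariant sheaves on }U\times O\}\simeq\{\text{sheaves of }\mathbb Z[\pi_0C_L(e)]\text{-modules on }U\}.\tag{2.1}$$

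## 3. Two lemmas on graded Lie algebras

Keep the notation of (F1), and write $\mathfrak h=\mathfrak h_x$ and $\mathfrak l=\operatorname{Lie}L$. Consider the proper map
$$\mu:\tilde V=L\times^QV_\ge\longrightarrow V,\qquad [l,X]\mapsto lX.$$
Let $\mathcal E$ be an $L_0$-equivariant sheaf on $V_\ge/V_>$. Its pullback to $L\times V_\ge$ descends to an $L$-equivariant sheaf $\tilde{\mathcal E}$ on $\tilde V$. Define
$$\operatorname{Ind}^i_{v,c}\mathcal E=R^i\mu_*\tilde{\mathcal E}.$$
This is a form of the spiral induction of Lusztig and Yun [LY]. It is unchanged when $(v,c)$ is multiplied by a positive number.

**Lemma 3.1.** *There are finitely many nilpotent $L$-orbits in $V$. Let $\mathcal F$ be an equivariant sheaf on $V$ whose stalks vanish outside one nilpotent orbit $O$. Then there are $v$ and $\mathcal E$ such that $\operatorname{Ind}^0_{v,2}\mathcal E\cong\mathcal F$ and $\operatorname{Ind}^i_{v,2}\mathcal E=0$ for $i>0$.*

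*Proof.* By the graded Jacobson–Morozov theorem, $e\in O$ belongs to an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $h\in\mathfrak l$ and $f\in V_{x,-r}$. If $e=0$, take $h=f=0$. After conjugation by $L$ we have $h\in X_*(A)\otimes\mathbb C$. Let $v$ be its real part. The eigenvalues of $\operatorname{ad}h$ are integers, so they agree with the $v$-weights. Denote the eigenspaces by $\mathfrak h(i)$, $\mathfrak l(i)$ and $V(i)$, and take $c=2$.

By $\mathfrak{sl}_2$-theory, $\operatorname{ad}e:\mathfrak l(i)\to V(i+2)$ is onto for $i\ge0$. Hence $L_0e$ is open in $V(2)$, and $Ne$ is open in $e+V_>$. Orbits of unipotent groups on affine varieties are closed, so $Ne=e+V_>$. Therefore
$$Qe=L_0e+V_>$$
is dense and open in $V_\ge$. In particular $V_\ge$ determines $O$. Since $V_\ge$ is a sum of weight spaces $V^a$, there are finitely many nilpotent orbits.

The filtration $\bigoplus_{j\ge i}\mathfrak h(j)$ depends only on $e$, because it is the weight filtration of $\operatorname{ad}e$. So $C_L(e)$ normalizes $\operatorname{Lie}Q$, and hence lies in $Q$. It follows that $\mu$ maps the open subset $L\times^QQe$ of $\tilde V$ isomorphically onto $O$.

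If $ln$ fixes $e$, with $l\in L_0$ and $n\in N$, then comparing components in $V(2)$ gives $le=e$. Thus $C_L(e)=C_{L_0}(e)\ltimes C_N(e)$. The unipotent group $C_N(e)$ is connected, so $\pi_0C_L(e)=\pi_0C_{L_0}(e)$.

By (2.1), the stalk $\mathcal F_e$ therefore defines an $L_0$-equivariant sheaf on $L_0e$. Let $\mathcal E$ be its extension by zero to $V(2)=V_\ge/V_>$. Then $\tilde{\mathcal E}$ is the extension by zero of $\mathcal F|_O$ from $L\times^QQe\cong O$. Hence $R\mu_*\tilde{\mathcal E}=R\mu_!\tilde{\mathcal E}=\mathcal F$. ∎

Let $\mathfrak k\subset\mathfrak h$ be the centralizer of a semisimple element of $V$. Let $\mathfrak z$ be the intersection of $V$ with the center of $\mathfrak k$. Let $\mathfrak z^\circ\subset\mathfrak z$ be the set of elements whose centralizer is exactly $\mathfrak k$.

Call an equivariant sheaf on $V$ **admissible** if it is locally constant on $\mathfrak z^\circ+e$ for every such $\mathfrak k$ and every nilpotent $e\in V\cap\mathfrak k$. Constant sheaves are admissible.

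**Lemma 3.2.** *If $c<0$, then $\operatorname{Ind}^i_{v,c}\mathcal E$ is admissible for all $\mathcal E$ and $i$.*

*Proof.* We use three properties of the singular support $SS$ of bounded complexes of abelian sheaves on manifolds [KS, Propositions 5.4.4, 5.4.5 and 5.4.13].

(i) If $f$ is proper and $(y,\xi)\in SS(Rf_*K)$, then $f^*\xi\in SS(K)$ at some point of $f^{-1}(y)$.

(ii) If $f$ is a submersion, then $SS(f^{-1}K)=f^*SS(K)$. If the singular support of a complex on the source annihilates the tangent spaces to the fibers, its cohomology sheaves are locally constant on the fibers.

(iii) If $SS(K)$ contains no nonzero conormal vector to a submanifold $\Omega$, then every covector in $SS(K|_\Omega)$ is the restriction of one in $SS(K)$.

Let $K=R\mu_*\tilde{\mathcal E}$. Identify real covectors on $V$ with $V_{x,-r}$ by the real part of the invariant form.

Let $(X,\xi)\in SS(K)$. The pullback of $\tilde{\mathcal E}$ to $L\times V_\ge$ comes from $V_\ge/V_>$. So by (i) and (ii), there is $l\in L$ such that $\xi$ annihilates $[\mathfrak l,X]+lV_>$. The first summand shows that $[X,\xi]\in\mathfrak l$ is orthogonal to $\mathfrak l$, and hence is zero. The second shows that all $v$-weights of $l^{-1}\xi$ are at least $-c>0$. Consequently
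$$[X,\xi]=0\quad\text{and}\quad\xi\text{ is nilpotent}.\tag{3.1}$$

Now fix $\mathfrak k$ and $e$. The decomposition $\mathfrak h=\mathfrak k\oplus\mathfrak k^\perp$ is graded and $\mathfrak k$-stable. Let $\Omega$ be the open set of those $X\in V\cap\mathfrak k$ for which $\operatorname{ad}X$ is invertible on $\mathfrak k^\perp$. It contains $\mathfrak z^\circ+e$.

For $X\in\Omega$ and $(X,\xi)\in SS(K)$, the first condition in (3.1) forces $\xi\in\mathfrak k$. The second then forces $\xi\in[\mathfrak k,\mathfrak k]$. Conormal vectors to $\Omega$ lie in $\mathfrak k^\perp$, so (iii) applies. Since $[\mathfrak k,\mathfrak k]$ is orthogonal to $\mathfrak z$, the set $SS(K|_\Omega)$ annihilates $\mathfrak z$.

By (ii), the cohomology sheaves of $K$ are locally constant on the fibers of $\Omega\to(V\cap\mathfrak k)/\mathfrak z$. One of these fibers contains $\mathfrak z^\circ+e$. ∎

## 4. Descent to a twisted Levi subgroup

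The next lemma is [KM, Lemma 2.3.3] in our setting. We include a proof.

**Lemma 4.1.** *Let $\gamma=\sigma+\gamma'$, where $\sigma\in\mathfrak t$ is homogeneous of degree $d$ with centralizer $M$, and $\gamma'\in\mathfrak t_{d+}$. For $x\in\mathcal B(G)$,*
$$\gamma\in\mathfrak g_{x,d}\iff x\in\mathcal B(M)\text{ and }\gamma'\in\mathfrak m_{x,d}.$$

*Proof.* By (F2) and Lemma 2.1(b), it suffices to show that $\gamma\in\mathfrak g_{x,d}$ implies $x\in\mathcal B(M)$. By tame descent we may assume that $T$ is split.

Choose a cocharacter with centralizer $M$, and let $\mathfrak g=\bigoplus_i\mathfrak g^i$ be its weight decomposition. By the Iwasawa decomposition there is $Y=\sum_{i>0}Y_i$, with $Y_i\in\mathfrak g^i$, such that $y=\exp(Y)x$ lies in $\mathcal B(M)$. Then $\exp(\operatorname{ad}Y)\gamma\in\mathfrak g_{y,d}$.

The lattices at $y$ are compatible with the weight decomposition. Taking the weight zero component gives $\gamma\in\mathfrak m_{y,d}$. By Lemma 2.1, $\bar\gamma=\bar\sigma+\bar\gamma'$ is a Jordan decomposition in $\mathfrak h_y$, and $\operatorname{ad}\bar\gamma$ is injective on the nonzero weight spaces. By considering the leading term of $Y_i$, we obtain
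$$[Y_i,\gamma]\in\mathfrak g_{y,d}\ \Longrightarrow\ Y_i\in\mathfrak g_{y,0}.$$

The weight $i$ component of $\exp(\operatorname{ad}Y)\gamma$ is $[Y_i,\gamma]$ plus a rational combination of iterated brackets of $Y_1,\dots,Y_{i-1}$ with $\gamma$. By induction on $i$, every $Y_i$ lies in $\mathfrak g_{y,0}$. The residue characteristic is zero, so $\exp(Y)\in P_y$. Hence $x=y$. ∎

**Lemma 4.2.** *The subspace $\{gP_x:gx\in\mathcal B(M)\}$ of $\mathrm{Fl}_x$ is the topological disjoint union of its $M(F)^0$-orbits. The orbit map identifies the orbit of $gP_x$ with $M(F)^0/P^M_{gx}$.*

*Proof.* By (F2) and (F3), the stabilizer of $gP_x$ in $M(F)^0$ is $P^M_{gx}$. So the orbit map is an injective morphism of ind-projective varieties. Preimages of bounded sets are bounded, because the embedding of buildings is isometric. Hence the orbit map is a closed topological embedding.

It remains to see that a bounded set meets only finitely many orbits. Fix a point $o$ in an apartment $\mathcal A_M$ of $M$. Any point of $\mathcal B(M)$ can be moved into $\mathcal A_M$ by $P_o^M$, which preserves the distance to $o$. A bounded subset of $\mathcal A_M$ contains finitely many points of $G(F)x$. Each of these has finitely many preimages in $\mathrm{Fl}_x$. ∎

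## 5. Constancy of homology

Fix a compact contractible semialgebraic set $U$. By a **family** we mean a continuous semialgebraic map $\gamma$ from $U$ to a finite-dimensional $\mathbb C$-subspace of $\mathfrak t$, such that $\operatorname{val}\alpha(\gamma(u))$ is independent of $u$ for every root $\alpha$.

For $p=(x,r)$ put
$$Y_p=\{(u,gP_x)\in U\times\mathrm{Fl}_x:g^{-1}\gamma(u)\in\mathfrak g_{x,r}\}.$$
Let $Y_p(u)$ be its fiber over $u$, and let $Y_p^0$ be its part over $G(F)^0/P_x$. These spaces are colimits of increasing sequences of compact semialgebraic sets. So they have the homotopy type of CW complexes, and their sheaf cohomology with constant coefficients is singular cohomology.

Let $\tilde Y_p\subset U\times G(F)/P_x^+$ be the preimage of $Y_p$. It is a principal $L_x$-bundle over $Y_p$, with an equivariant map
$$\operatorname{ev}:\tilde Y_p\to V_p,\qquad(u,g)\mapsto\overline{g^{-1}\gamma(u)}.$$
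For an equivariant sheaf $\mathcal F$ on $V_p$, the sheaf $\operatorname{ev}^{-1}\mathcal F$ descends to a sheaf $\mathcal F^\natural$ on $Y_p$. The functor $\mathcal F\mapsto\mathcal F^\natural$ is exact. Using the map $(u,\operatorname{ev})$, we define it in the same way for equivariant sheaves on $U\times V_p$.

Call $\mathcal F$ **good** if the restriction map
$$H^*(Y_p,\mathcal F^\natural)\longrightarrow H^*(Y_p(u),\mathcal F^\natural)$$
is an isomorphism for every $u\in U$. By the five lemma, an extension of good sheaves is good.

Call the point $p$ **good** if every equivariant sheaf on $V_p$ is good. Right translation by $g\in G(F)$ identifies all these constructions for $(gx,r)$ with those for $(x,r)$. So goodness of points is $G(F)$-invariant.

**Lemma 5.1.** *Let $p=(x,r)$ and $p'=(x+v,r+c)$, with $(v,c)$ small as in (F1). Let $\mathcal E$ be an equivariant sheaf on $V_{p'}$.*

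(a) *If every $\operatorname{Ind}^i_{v,c}\mathcal E$ is good, then $\mathcal E$ is good.*

(b) *If $\mathcal E$ is good and $\operatorname{Ind}^i_{v,c}\mathcal E=0$ for $i>0$, then $\operatorname{Ind}^0_{v,c}\mathcal E$ is good.*

*Proof.* By (F1) there is a projection $q:Y_{p'}\to Y_p$, and there are $L_x$-equivariant identifications
$$\tilde Y_p\times_{Y_p}Y_{p'}=\{(u,g,lQ):l^{-1}\operatorname{ev}(u,g)\in V_\ge\}=\tilde Y_p\times_V\tilde V.$$
The pullbacks of $\mathcal E^\natural$ and $\tilde{\mathcal E}$ to this space agree. So $q$ is locally a base change of $\mu$, and proper base change gives
$$R^iq_*(\mathcal E^\natural)=(\operatorname{Ind}^i_{v,c}\mathcal E)^\natural,$$
compatibly with restriction to $Y_p(u)$. Both assertions follow by comparing the Leray spectral sequences of $q$ and of its restriction over $u$. ∎

**Proposition 5.2.** *Let $d\in\frac1m\mathbb Z$, and let $\gamma$ be a family with values in $\mathfrak t_d$.*

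$(\mathrm A_d)$ *Every point $(x,r)$ with $r<d$ is good.*

$(\mathrm B_d)$ *For every $x$, every admissible sheaf on $V_{x,d}$ is good.*

*Proof.* Fix $T$ and a real number $R$. We treat simultaneously all groups $G$ with maximal torus $T$, and all families whose finite root valuations are at most $R$. We prove $(\mathrm A_d)$ for $d>R$, and then the implications
$$(\mathrm A_{d+1/m})\Longrightarrow(\mathrm B_d)\Longrightarrow(\mathrm A_d).$$
The proposition follows by descending induction on $d$.

**Step 1: $(\mathrm A_d)$ holds for $d>R$.** All root valuations are at least $d$, so they are infinite and $\gamma(u)$ is central. Hence $\gamma(u)\in\mathfrak g_{x,d}$ for all $x$. For $r<d$ we get $Y_{x,r}=U\times\mathrm{Fl}_x$ and $\operatorname{ev}=0$. Since $L_x$ is connected, $\mathcal F^\natural$ is constant. Since $U$ is contractible, $\mathcal F$ is good.

**Step 2: $(\mathrm A_{d+1/m})$ implies $(\mathrm B_d)$.** Write $\gamma(u)=\sigma(u)+\gamma'(u)$, with $\sigma(u)$ homogeneous of degree $d$ and $\gamma'(u)\in\mathfrak t_{d+1/m}$. The roots of the centralizer $M$ of $\sigma(u)$ are those with $\operatorname{val}\alpha(\gamma(u))>d$. So $M$ is independent of $u$. These roots satisfy $\alpha(\gamma')=\alpha(\gamma)$. Hence $\gamma'$ is a family for $M$, and $(\mathrm A_{d+1/m})$ applies to it.

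By Lemmas 4.1 and 4.2, there is a topological decomposition
$$Y_{x,d}\cong\coprod_jY^{M,0}_{y_j,d},\qquad y_j=g_jx\in\mathcal B(M),\tag{5.1}$$
where the spaces on the right are formed with $\gamma'$.

Let $\mathcal F$ be admissible. The cohomology of a disjoint union is the product of the cohomologies, so we may treat one piece at a time. Translation by $g_j$ preserves admissibility, so we may assume $g_j=1$ and $y_j=x$. For $g\in M(F)^0$ with $(u,gP_x)$ in this piece,
$$\overline{g^{-1}\gamma(u)}=\bar\sigma(u)+\overline{g^{-1}\gamma'(u)}.$$
By Lemma 2.1(a), the last term lies in the nilpotent cone $\mathcal N$ of $V^M_{x,d}$.

Let $\mathcal G$ be the pullback of $\mathcal F$ along the $L^M_x$-equivariant map
$$U\times\mathcal N\to V_{x,d},\qquad(u,e)\mapsto\bar\sigma(u)+e,$$
extended by zero to $U\times V^M_{x,d}$. On our piece, $\mathcal F^\natural$ coincides with the sheaf $\mathcal G^\natural$ formed for $(M,\gamma')$.

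By Lemma 3.1, $\mathcal G$ has a finite filtration whose subquotients are the extensions by zero of the sheaves $\mathcal G|_{U\times O}$, for the orbits $O\subset\mathcal N$. Fix $e\in O$. By Lemma 2.1(b), all $\bar\sigma(u)$ have the same centralizer $\mathfrak h_x^M$. Admissibility therefore shows that $\mathcal G|_{U\times\{e\}}$ is locally constant. It is constant because $U$ is contractible.

By (2.1), $\mathcal G|_{U\times O}$ is then pulled back from an equivariant sheaf on $O$. So each subquotient is pulled back from an equivariant sheaf on $V^M_{x,d}$, and is good by $(\mathrm A_{d+1/m})$. Thus $\mathcal G$ is good for $(M,\gamma')$. The restriction isomorphism passes to the open and closed subset $Y^{M,0}_{x,d}\subset Y^M_{x,d}$. This proves $(\mathrm B_d)$.

**Step 3: $(\mathrm B_d)$ implies $(\mathrm A_d)$.** Suppose that some point $(x,r)$ with $r<d$ is not good. Let $r^*\le d$ be the supremum of the levels $r$ of such points.

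Fix an apartment $\mathcal A$. It has a compact subset meeting every $G(F)$-orbit in $\mathcal B(G)$. So there is a sequence of non-good points $p_n\in\mathcal A\times(-\infty,d)$ converging to some $p=(x,r^*)$. Write $p_n=p+(v_n,c_n)$. For large $n$, Lemma 5.1 applies to $p$ and $p_n$.

If $r^*=d$, then $c_n<0$. By Lemma 3.2, every sheaf $\operatorname{Ind}^i_{v_n,c_n}\mathcal E$ is admissible, and hence good by $(\mathrm B_d)$. By Lemma 5.1(a), $p_n$ is good for large $n$. This is a contradiction.

If $r^*<d$, then for every $v$ the point $(x+\eta v,r^*+2\eta)$ is good for all small $\eta>0$, by the definition of $r^*$. By Lemmas 3.1 and 5.1(b), every equivariant sheaf on $V_p$ that vanishes outside a single nilpotent orbit is good. Taking extensions, every equivariant sheaf supported on the nilpotent cone is good.

By Lemma 2.1(a), $\operatorname{ev}$ takes values in that cone, so $\mathcal F^\natural$ depends only on the restriction of $\mathcal F$ to it. Hence $p$ is good. By Lemma 5.1(a), $p_n$ is good for large $n$, which is again a contradiction. ∎

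**Proof of Theorem 1(1).** Take the inclusion $U\subset\mathfrak t$ as the family. Let $d$ be the least element of $\frac1m\mathbb Z$ with $d\ge r$, so that $\mathfrak t_r=\mathfrak t_d$. The constant sheaf $\mathbb Q/\mathbb Z$ on $V_{x,r}$ is good, by $(\mathrm A_d)$ if $r<d$ and by $(\mathrm B_d)$ if $r=d$. We have
$$H^i(-,\mathbb Q/\mathbb Z)=\operatorname{Hom}(H_i(-,\mathbb Z),\mathbb Q/\mathbb Z).$$
Since $\mathbb Q/\mathbb Z$ is an injective cogenerator, the inclusion induces an isomorphism on integral homology. ∎

## 6. Simple connectivity

**Proposition 6.1.** *Let $\gamma$ be a family with values in $\mathfrak t_{0+}$. Then $Y^0_{x,0}$ is obtained from a copy of $U$ by successively attaching cells of dimension at least $2$. In particular, it is connected and simply connected.*

*Proof.* Choose an alcove $\mathfrak C$ whose closure contains a point $o\in\mathcal B(T)$. Let $I$ be its Iwahori subgroup, with Lie algebra $\mathfrak i$. Then $\gamma(U)\subset\mathfrak g_{o,0+}\subset\mathfrak i$. After translating $x$ by $G(F)^0$, we may assume that $x\in\overline{\mathfrak C}$.

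Fix an apartment containing $\mathfrak C$, with affine Weyl group $W$, and let $W_x$ be the stabilizer of $x$. The space $G(F)^0/P_x$ is the disjoint union of the cells $IwP_x/P_x$, where $w$ has minimal length in $wW_x$. For such $w$, the projection $IwI/I\to IwP_x/P_x$ is bijective.

Let $Y_w$ be the part of $Y^0_{x,0}$ over the cell of $w$, and put $Y^{(n)}=\bigcup_{\ell(w)\le n}Y_w$. The spaces $Y^{(n)}$ are compact, their colimit is $Y^0_{x,0}$, and $Y^{(0)}=U$.

Fix such a $w$ of length $n>0$. Write $w=w's$, with $s$ a simple reflection and $\ell(w')=n-1$. Let $P_s=I\cup IsI$, and let $\mathfrak p_s^+\subset\mathfrak i$ be the Lie algebra of its pro-unipotent radical. Put
$$D=\{(u,gI)\in U\times Iw'I/I:g^{-1}\gamma(u)\in\mathfrak p_s^+\}.$$
Its closure $\bar D$ in $U\times G(F)^0/I$ is compact and semialgebraic, and $D$ is open in $\bar D$. Consider the $\mathbb P^1$-bundle
$$\Sigma=\{(u,gI,g'I):(u,gI)\in\bar D,\ g'\in gP_s\}\longrightarrow\bar D.$$
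Let $\partial\Sigma$ be the union of the section $g'I=gI$ and the preimage of $\bar D\setminus D$.

The lattice $\mathfrak p_s^+$ is $P_s$-stable and lies in $\mathfrak g_{x,0}$. So we have a continuous map
$$\varphi:\Sigma\to Y^{(n)},\qquad(u,gI,g'I)\mapsto(u,g'P_x).$$
On $\bar D\setminus D$, the point $gI$ lies in a cell of length at most $n-2$. It follows that $\varphi(\partial\Sigma)\subset Y^{(n-1)}$.

We claim that $\varphi$ maps $\Sigma\setminus\partial\Sigma$ bijectively onto $Y_w$. The pairs $(gI,g'I)$ with $gI\in Iw'I/I$, $g'\in gP_s$ and $g'I\ne gI$ are the pairs $(iw'I,iwI)$ with $i\in I$. They correspond bijectively to the points of $IwP_x/P_x$. So it suffices to show that $(u,iwP_x)\in Y_w$ implies $(u,iw'I)\in D$.

Put $X=i^{-1}\gamma(u)$, which lies in $\mathfrak i\cap\mathfrak g_{wx,0}$. Let $\psi$ be an affine root that is positive on $\mathfrak C$ and nonnegative at $wx$. Then $\psi$ is positive on $w\mathfrak C$. Otherwise it would vanish at $wx$, and its reflection would shorten $w$ within $wW_x$. It is then also positive on $w'\mathfrak C$, which lies on a minimal gallery from $\mathfrak C$ to $w\mathfrak C$.

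Therefore $w'^{-1}X\in\mathfrak i\cap s\mathfrak i$. Its image in $\operatorname{Lie}(P_s/P_s^+)$ lies in two opposite Borel subalgebras, so it is semisimple. By Lemma 2.1(a) it is also nilpotent, so it is zero. This proves the claim.

A continuous bijection from a compact space to a Hausdorff space is a homeomorphism. So $Y^{(n)}$ is obtained from $Y^{(n-1)}$ by gluing the spaces $\Sigma$ along $\partial\Sigma$, one for each $w$ of length $n$.

Triangulate $\bar D$ so that $\bar D\setminus D$ is a subcomplex. Over a closed simplex, $\Sigma$ with its section is a trivial bundle of pointed $2$-spheres. Hence $\Sigma$ is obtained from $\partial\Sigma$ by attaching one cell of dimension $k+2$ for each open $k$-simplex in $D$. This proves the first assertion. The second follows because attaching such cells preserves connectedness and simple connectivity, and every loop lies in some $Y^{(n)}$. ∎

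**Proof of Theorem 1(2).** Apply (5.1) with $d=0$, and apply Proposition 6.1 to $(M,\gamma')$. This shows that every component of $X_{x,0}(U)$ is simply connected. Taking $U$ to be a point gives the same for $X_{x,0}(\gamma)$.

By part (1), the inclusion is a bijection on components and a homology isomorphism on each component. Both spaces have CW homotopy type, so Whitehead's theorem shows that the inclusion is a homotopy equivalence. ∎

## 7. Proofs of the corollaries

**Proof of Corollary 2.** Consider the complex vector space
$$\{\gamma\in\mathfrak t_r:\operatorname{val}\alpha(\gamma)\ge\rho(\alpha)\text{ for all }\alpha\}.$$
Inside it, $S_{\rho,r}$ is defined by the nonvanishing of finitely many linear forms. So for distinct $\gamma_0,\gamma_1\in S_{\rho,r}$, the complex line through them meets $S_{\rho,r}$ in a cofinite set. Join them in this set by an embedded polygonal arc $U$. Theorem 1 applies to both of the $T(F)$-equivariant inclusions
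$$X_{x,r}(\gamma_0)\hookrightarrow X_{x,r}(U)\hookleftarrow X_{x,r}(\gamma_1).\tag{7.1}$$
This gives the first two assertions.

The set $S$ is open in a finite-dimensional vector space, so each of its points has a neighborhood basis of closed balls. Applying Theorem 1(1) to these balls identifies the stalks of $R^i\pi_*\mathbb Z$. It also shows that on the interior of a closed ball $B$, the natural map from the constant sheaf $H^i(X_{x,r}(B),\mathbb Z)$ to $R^i\pi_*\mathbb Z$ is an isomorphism on stalks. ∎

**Proof of Corollary 3.** Choose $g_i\in G(\bar F)$ such that the elements $\tilde\gamma_i=g_i\gamma_i$ lie in the fixed Cartan subalgebra and give the same pair $(w,\rho)$. Then $g_0\tau(g_0)^{-1}$ represents $w$. Hence $\delta=g_0^{-1}\tilde\gamma_1$ is $\tau$-fixed, and it lies in the Lie algebra of the centralizer $T$ of $\gamma_0$.

The elements $\delta$ and $\gamma_1$ are conjugate over $\bar F$. Since $F$ has cohomological dimension one, $H^1(F,T)=0$, so they are conjugate over $F$. We may therefore assume that $\gamma_0$ and $\gamma_1$ lie in the same $S_{\rho,0}$. Then (7.1) gives the homotopy equivalence and its compatibility with $T(F)$.

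Suppose that $P_x$ is an Iwahori subgroup, and let $s$ be a simple affine reflection with parahoric $P_y\supset P_x$. As in Lemma 5.1, the projection $X_{x,0}(\gamma)\to X_{y,0}(\gamma)$ is pulled back from the Grothendieck–Springer map $\mu$ of $\operatorname{Lie}L_y$. Lusztig's action of $s$ is defined by pulling back its equivariant action on $R\mu_*\mathbb Q$; see [Yun]. The same definition applies to $X_{x,0}(U)$ and commutes with restriction to fibers. This proves (1).

For (2), the fibers $X_{x,0}(\gamma_i)$ are locally of finite type [KL]. The group $\Lambda$ acts faithfully on $\mathcal B(T)$ by a discrete group of translations. So it acts freely and properly discontinuously on the fibers, and the quotients are homotopy equivalent to the Borel constructions. The equivariant maps (7.1) induce weak equivalences of Borel constructions. The quotients are complex analytic spaces and so have CW type. Hence they are homotopy equivalent. ∎

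**Proof of Corollary 4.** Choose local coordinates $(\varepsilon,y)$ such that the line $\varepsilon=0$ is transverse to the singularity. The singularity is defined by a Weierstrass polynomial in $y$ whose degree $n$ is the multiplicity. Let $\gamma\in\mathfrak{gl}_n(\mathbb C[[\varepsilon]])$ be its companion matrix.

By Laumon [La], the compactified Jacobian is homeomorphic to $\Lambda\backslash X_{x,0}(\gamma)$. Here $P_x=\mathrm{GL}_n(\mathbb C[[\varepsilon]])$, and $\Lambda$ is generated by uniformizers of the field factors of $F[\gamma]$. By Corollary 3(2), it remains to recall why the topological type determines the root valuation datum.

The Puiseux roots $y_1,\dots,y_n$ are the leaves of a rooted tree in which the paths to $y_i$ and $y_j$ separate at height $\operatorname{val}(y_i-y_j)$. This tree, with its heights and its $\tau$-action, determines the datum. Its quotient by $\tau$ is the Eggers–Wall tree.

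The stabilizer of the point at height $b$ on the path to $y_i$ is generated by $\tau^k$, where $k$ is the least common denominator of the characteristic exponents of $y_i$ smaller than $b$. The quotient map has a continuous section, obtained by lifting one branch at a time. So the quotient tree, its heights and the integers $k$ determine the tree with its action. For transverse coordinates, these data are invariants of the embedded topological type [Wa, Chapters 4–5]. ∎

## References

[BH] P. Boixeda Alvarez, D. K. Hoang, *Affine Springer fibers and Slodowy varieties*, arXiv:2611.15962.

[Ch] Z. Chen, *On the dependence of the affine Springer fibers on their root valuation datum*, arXiv:2404.08209.

[De] S. DeBacker, *Homogeneity results for invariant distributions of a reductive p-adic group*, Ann. Sci. École Norm. Sup. 35 (2002).

[GKM1] M. Goresky, R. Kottwitz, R. MacPherson, *Purity of equivalued affine Springer fibers*, Represent. Theory 10 (2006).

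[GKM2] M. Goresky, R. Kottwitz, R. MacPherson, *Codimensions of root valuation strata*, Pure Appl. Math. Q. 5 (2009).

[KL] D. Kazhdan, G. Lusztig, *Fixed point varieties on affine flag manifolds*, Israel J. Math. 62 (1988).

[KM] J.-L. Kim, F. Murnaghan, *Character expansions and unrefined minimal K-types*, Amer. J. Math. 125 (2003).

[KP] T. Kaletha, G. Prasad, *Bruhat–Tits theory: a new approach*, Cambridge University Press, 2023.

[KS] M. Kashiwara, P. Schapira, *Sheaves on manifolds*, Springer, 1990.

[KT] O. Kivinen, C.-C. Tsai, *Shalika germs for tamely ramified elements in $GL_n$*, arXiv:2209.02509.

[La] G. Laumon, *Fibres de Springer et jacobiennes compactifiées*, arXiv:math/0204109.

[LY] G. Lusztig, Z. Yun, *$\mathbb Z/m$-graded Lie algebras and perverse sheaves, I*, arXiv:1602.05244.

[Mi] I. Mirković, *Character sheaves on reductive Lie algebras*, arXiv:math/0411532.

[MP] A. Moy, G. Prasad, *Unrefined minimal K-types for p-adic groups*, Invent. Math. 116 (1994).

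[PR] G. Pappas, M. Rapoport, *Twisted loop groups and their affine flag varieties*, with an appendix by T. Haines and M. Rapoport, Adv. Math. 219 (2008).

[RY] M. Reeder, J.-K. Yu, *Epipelagic representations and invariant theory*, J. Amer. Math. Soc. 27 (2014).

[Ts] C.-C. Tsai, *Inductive structure of Shalika germs and affine Springer fibers*, arXiv:1512.00445.

[Wa] C. T. C. Wall, *Singular points of plane curves*, Cambridge University Press, 2004.

[Yu] J.-K. Yu, *Construction of tame supercuspidal representations*, J. Amer. Math. Soc. 14 (2001).

[Yun] Z. Yun, *Lectures on Springer theories and orbital integrals*, arXiv:1602.01451.
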